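# Deterministic symmetry breaking in linear work and logarithmic depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghaffari and Jiang, and independently Hutton and Melrod, recently gave deterministic parallel algorithms for maximal independent set (MIS) with $O(n+m)$ work and $\mathrm{poly}(\log n)$ depth. We keep the linear work and reduce the depth to $O(\log n)$ on the common CRCW PRAM and $O(\log^2 n)$ on the EREW PRAM. These are the depths of Luby's randomized algorithm. The same bounds hold for maximal matching and $(\Delta+1)$-coloring. We also improve the deterministic linear-work approximation ratio for set cover from $O(\log d\,\log\log n)$ to $(1+\varepsilon)H_d$, where $d$ is the largest set size and $H_d\le 1+\ln d$ is the harmonic number.

## 1. Introduction

### Previous results

Let $G$ be a simple graph with $n$ vertices and $m$ edges, and put $N=n+m$. The main earlier deterministic bounds are as follows.

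| Source | Problem | Work | Depth |
|---|---|---|---|
| Luby [Lub86] | MIS | $\tilde O(mn^2)$ | $O(\log^2 n)$ |
| Goldberg–Spencer [GS89] | MIS | $O(N\log^2 n)$ | $O(\log^3 n)$ |
| Han [Han96] | MIS | $O(N\log n)$ | $O(\log^{2.5}n)$ |
| Harris [Har17] | MIS | $Nn^{o(1)}$ | $\tilde O(\log^2 n)$ |
| Han [Han95], improving Kelsen [Kel94] | matching | $O(N)$ | $O(\log^3 n)$ |
| Han [Han96] | coloring | $O(N\log^2 n)$ | $O(\log^2 n\log\log n)$ |
| Ghaffari–Grunau [GG25] | MIS, matching | $N\,\mathrm{poly}(\log\log n)$ | $\mathrm{poly}(\log n)$ |
| Ghaffari–Jiang [GJ26] | all three | $O(N)$ | $\mathrm{poly}(\log n)$ |
| Hutton–Melrod [HM26] | MIS, coloring | $O(N)$ | $\mathrm{poly}(\log n)$ |

The first six rows are for exclusive-write machines. The algorithms of [GJ26] use the arbitrary CRCW PRAM. Those of [HM26] use CREW for MIS and common CRCW for coloring.

For set cover, [GJ26] obtains ratio $O(\log d\log\log n)$ in linear work. A logarithmic ratio was known with polylogarithmic work overhead [BRS94], or in linear work with randomization [BPT11].

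### New results

As in [GJ26], graphs are given by adjacency arrays with cross pointers between the two copies of each edge.

**Theorem 1.** An MIS, a maximal matching, and a proper coloring that gives each vertex $v$ a color in $\{0,\dots,\deg v\}$ can each be computed deterministically with $O(n+m)$ work and

- $O(\log n)$ depth on the common CRCW PRAM, or
- $O(\log^2 n)$ depth on the EREW PRAM.

**Theorem 2.** Fix $\varepsilon>0$. Consider an unweighted set cover instance whose incidence graph has size $N$ and whose sets have at most $d\ge2$ elements. A $(1+\varepsilon)H_d$-approximate cover can be computed deterministically on the EREW PRAM with $O(N)$ work and $O(\log d\log^2N)$ depth.

Theorem 1 matches or improves both the work and the depth of every row of the table. We do not claim that its depth is optimal: with randomization and $O(m\log^2n)$ work, MIS has EREW depth $O(\log n)$ [GH21]. Our constants are large and not optimized.

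### Method and credit

We derandomize a round of Luby's algorithm by gradually rounding its probabilities while nearly preserving a quadratic objective, following [GK21, FGGKR23, GG25, GJ26]. There, a step doubles the surviving probabilities and goes through the classes of a defective coloring one at a time.

Our step multiplies the surviving probabilities by $2^b$ and tries all $2^{O(b)}$ seeds of a hash function at once. This costs a factor $2^{O(b)}$ in work, but it shrinks the instance by a factor $2^b$. So $b$ can grow geometrically from step to step.

After $t$ rounds the graph itself has shrunk by $2^{\Omega(t)}$. Round $t$ can therefore start at $b=\Theta(t)$, and it needs only about $1+\log(\log n/t)$ steps. These counts sum to $O(\log n)$.

The main ingredients are a hashing lemma for implicitly given quadratic terms (Lemma 6) and a potential that forces the shrinkage (Theorem 7). Spending spare processors on a faster seed search goes back at least to [Han96]. Objectives built from products of linear forms appear in [Lub93, Har17].

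## 2. Passes and their cost

Logarithms are base 2, and $N$ exceeds a suitable constant. Put
$$L=\lceil\log N\rceil,\qquad \eta=L^{-2},\qquad \tau=\lceil L^{1/3}\rceil,\qquad \lambda(k)=1+\log(L/k).$$
At most $L/2^i$ integers $k\ge1$ satisfy $\log(L/k)\ge i$. Hence
$$\sum_{k=1}^L\lambda(k)^2=O(L).\tag{1}$$

Words have $\Theta(L)$ bits. Arithmetic (including multiplication and division), shifts and bitwise operations take constant time, and so does $\lfloor\log z\rfloor$ [FW93]. All nonzero quantities below have magnitude between $N^{-O(1)}$ and $N^{O(1)}$, and we store them in fixed point with $O(L)$ bits.

A **scan** takes an array of nonnegative numbers $z_i$, cut into consecutive segments. For each segment it returns:

- a total $T$ with $\sum z_i\le T\le(1+\eta)\sum z_i$;
- offsets $o_i$ such that the intervals $[o_i,o_i+z_i)$ are disjoint, in order, and contained in $[0,T)$.

Every cell also learns $T$ and the index and content of the first cell of its segment. Integer inputs give integer outputs. On the EREW PRAM our scans are exact.

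A **pass of size $\ell$** consists of $O(1)$ operations of three kinds: a scan of $\ell$ cells, a constant-time step of $\ell$ processors, or finding the minimum of $\sqrt\ell$ numbers. The **volume** of a computation is the total size of its passes.

With $O(1)$ passes we can do the following.

- Estimate sums and broadcast within lists.
- Give each item $i$ its own $z_i$ consecutive cells in a new array of length at most $2\sum z_i$. Unused cells are blank and are ignored.
- In particular, delete items and compact an array. Cross pointers are updated by leaving each item's new address in its old cell.
- Send data along edges using cross pointers.

When a datum is needed by $r$ processors, we first make $r$ copies of it. This avoids concurrent reads on the EREW PRAM.

For the CRCW bounds we use the following result of Goldberg and Zwick [GZ95, Theorem 4.2]; see also [KSS26, Appendix A].

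> For every fixed $a>0$, a deterministic common CRCW algorithm with constant depth and $O(r^2)$ work does the following. Given $r$ nonnegative integers $z_i$ of $\log r$ bits, it finds integers $0=P_0,P_1,\dots,P_r$ with $P_i-P_{i-1}\ge z_i$ and $P_r\le(1+(\log r)^{-a})\sum z_i$.

**Lemma 3.** A pass of size $\ell\le N^{O(1)}$ can be executed

(a) on the EREW PRAM with $O(\ell)$ work and $O(L)$ depth;

(b) on the common CRCW PRAM with $O(2^k\ell)$ work and $O(\lambda(k))$ depth, for any $\tau\le k\le L$;

(c) on the common CRCW PRAM with $O(\ell+2^\tau)$ work and $O(\tau)$ depth.

*Proof.* Part (a) is standard segmented prefix computation. On the CRCW PRAM a minimum is found by comparing all pairs, so only scans need attention.

Consider one segment of at most $d$ integers, with maximum $M>0$. Divide its entries by $\lceil M/d^2\rceil$ and round up. Pad with zeros to length $d^3$, apply the Goldberg–Zwick algorithm with $a=9$, and scale back. Rounding increases the sum by at most $M/d$, so the relative error is $O((\log d)^{-9})$.

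Do this for every subinterval of a block of $d$ cells, finding maxima and segment boundaries by brute force. This scans the block in constant depth and $O(d^8)$ work.

For a longer array, of length $\ell'$, cut it into blocks of $d$ cells and scan each block. The blocks cut the segments into pieces, and only the first and last piece of a block can belong to a longer segment. Write their totals, with their segment boundaries, into an array of length $2\lceil\ell'/d\rceil$; the second entry is zero if the two pieces coincide. Scan this array recursively and add the resulting offsets to those inside the pieces. Totals and first cells are passed down in the same way.

For (b), put $\sigma=2^k\ell/\ell'$ at the current level and use $d=2^{\lfloor(\log\sigma)/16\rfloor}$. The level costs $O(\ell'd^8)=O(2^k\ell/\sqrt\sigma)$ work. If there is a next level, its value of $\sigma$ is at least $\sigma d/4\ge\sigma^{21/20}$. Since $2^k\le\sigma\le N^{O(1)}$, there are $O(\lambda(k))$ levels, and the total work is $O(2^k\ell)$. Each level has relative error $O(\tau^{-9})=O(L^{-3})$, so the total error is at most $\eta$.

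For (c), first run $\tau$ levels with $d=4$ and exact sums. At most $2^{-\tau}\ell+3$ cells remain. Then apply (b) with $k=\tau$. ∎

We use two abbreviations for the cost of a computation on an input of size $s$.

- It is **$b$-cheap** if it uses $O(1)$ passes and volume $2^{O(b)}s$ when $2^b\ge L$, and $O(\log^3L)$ passes and volume $2^{O(b)}s+L^{O(1)}$ otherwise.
- It is **$k$-fast** if it uses $O(\lambda(k))$ passes and volume $2^{O(k)}s$ when $2^k\ge L$, and $O(\log^4L)$ passes and volume $2^{O(k)}s+L^{O(1)}$ otherwise.

**Lemma 4.** Let $\rho<1$ and $k_0$ be constants, and let $s=O(N)$. Suppose that round $t=0,1,\dots$ of an algorithm has an input of size $O(\rho^ts)$ and can be made $k$-fast for any chosen $k\in[k_0,L]$. Then the algorithm can be run with $O(s)+N^{o(1)}$ work, in depth $O(L^2)$ on the EREW PRAM and $O(L)$ on the common CRCW PRAM.

*Proof.* There are $O(L)$ rounds. Use $k_t=k_0+\lfloor\kappa t\rfloor$ for a small constant $\kappa>0$. Then $k_t\le L$, and each value is used $O(1)$ times. On the CRCW PRAM, execute passes by Lemma 3(c) while $k_t<\tau$, and by Lemma 3(b) with $k=k_t$ afterwards.

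In both models, round $t$ costs $2^{O(k_t)}\rho^ts+N^{o(1)}$ work. For small $\kappa$ the first terms sum to $O(s)$.

By (1), there are $O(\tau\log^4L+\sum_k\lambda(k))=O(L)$ passes in total. This gives the EREW depth. The CRCW depth is $O(\tau^2\log^4L+\sum_k\lambda(k)^2)=O(L)$. ∎

## 3. Hashing with few collisions

Variables have distinct integer **names** in $[0,N)$. Every copy of a name $u$ carries a codeword $C(u)$, which we compute once at the start as follows.

Let $r=\lceil L/100\rceil$. A random $8r\times r$ Toeplitz matrix over $\mathbb F_2$ maps a fixed nonzero vector to a uniform vector. By Hoeffding's inequality, the image has weight below $r$ with probability at most $e^{-9r/4}<2^{-r}$. So some such matrix maps every nonzero vector to weight at least $r$. Exhaustive search finds one with $2^{10r}r^{O(1)}=o(N)$ work and $O(L)$ depth.

Split $u$ into 100 blocks of $r$ bits, and let $C(u)$ be the concatenation of their images. Codewords occupy $O(1)$ words, and distinct codewords differ in at least a $1/800$ fraction of their positions.

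For $u<2^i$ we have $C(u+2^i)=C(u)\oplus C(2^i)$. After making $2^i$ copies of each $C(2^i)$, we can therefore tabulate all codewords by doubling, with $O(N)$ work and $O(L)$ EREW depth.

**Lemma 5.** Suppose we are given an integer $1\le b=O(L)$ and an array of $\ell$ cells holding pairs of distinct names, with nonnegative weights of total $W$. A $b$-cheap computation finds a function $h$ from names to $[0,2^{O(b)})$ such that the pairs with $h(u)=h(v)$ have weight at most $2^{-b}W$. Evaluating $h$ on an array of names is also $b$-cheap.

*Proof.* Assume $W>0$.

*Case $2^b\ge L$.* We hash modulo a prime, as in [FKS84]. There are at least $2^{2b+1}$ primes below $2^{4b+2}$, and we identify them by testing all divisors. For each pair, fewer than $L\le2^b$ primes divide $u-v$. So the average collision weight of $h(u)=u\bmod p$ over these primes is at most $2^{-b-1}W$. Estimate the collision weights of all the primes in parallel and take the smallest estimate.

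*Case $2^b<L$.* Compute $\hat W\in[W,2W]$, and replace each pair of weight $w$ by $\lceil w\ell/\hat W\rceil$ unweighted copies. There are at most $2\ell$ copies.

We repeatedly select a position of the codewords. Some position separates at least $1/800$ of the copies not yet separated. Using estimated counts, we select one that separates at least $1/1600$ of them. After $1600(b+2)$ selections, at most $2^{-b-1}\ell$ copies are unseparated. Their pairs have weight at most $2^{-b-1}\hat W\le2^{-b}W$. Let $h(u)$ consist of the selected bits of $C(u)$.

Each selection requires the number of ones in every position of the $O(\ell)$ strings $C(u)\oplus C(v)$. We count in all positions simultaneously with word operations; a similar device is used in [GJ26]. Represent a vector of $i$-bit counters by $i$ strings, where string $j$ holds bit $j$ of every counter. Two such vectors are added with $O(i)$ bitwise operations, by ripple carry.

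Add the strings along a binary tree for $\lceil2\log L\rceil$ levels. This takes $O(\log^2L)$ steps and volume $\sum_iO(i\lceil\ell/2^i\rceil)=O(\ell+\log^2L)$. Only $O(\ell/L^2+1)$ vectors remain. Unpack them, sum each position by a scan, and take the largest total. One selection thus costs $O(\log^2L)$ passes and volume $O(\ell+L^2)$. There are $O(b)=O(\log L)$ selections. ∎

The next lemma handles all pairs inside a list without enumerating them.

**Lemma 6.** Suppose we are given $1\le b=O(L)$ and lists occupying $\ell$ cells in total. List $i$ holds distinct names $u$, each with weights $\alpha_{iu},\alpha'_{iu}\ge0$. Put $Z=\sum_i(\sum_u\alpha_{iu})(\sum_u\alpha'_{iu})$. A $b$-cheap computation finds a function $h$, with range and evaluation cost as in Lemma 5, such that
$$\sum_i\ \sum_{u\ne v,\ h(u)=h(v)}\alpha_{iu}\alpha'_{iv}\le2^{-b}Z.$$

*Proof.* Put $K=2^{b+9}$. Fix a list and drop the index $i$. Let $R$ be its number of cells, rounded up to a power of two. Let $\hat\alpha$ and $\hat\alpha'$ overestimate its two sums by a factor of at most 2. Discard the list if either is zero. Give $u$
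$$t_u=\lceil KR\alpha_u/\hat\alpha\rceil+\lceil KR\alpha'_u/\hat\alpha'\rceil$$
tokens, so that $\sum t_u\le4KR$.

A scan places the tokens in a table with $8K$ rows and $R$ columns, so that the tokens of each name are consecutive in row-major order. For every ordered pair of tokens in the same column with different names, create that pair of names with weight $\hat\alpha\hat\alpha'/R$.

Over all lists, this creates $O(K^2\ell)$ pairs of total weight at most $256K^2Z$. Lemma 5 with parameter $b+9$ gives a function $h$ under which the colliding pairs weigh at most $256KZ$.

Return to one list, and let $M$ be the number of its created pairs that collide. Let $t_{u,r}$ be the number of tokens of $u$ in column $r$. Since the tokens of $u$ are consecutive, $t_{u,r}\le t_u/R+1$. By Cauchy–Schwarz,
$$\sum_c\Big(\sum_{h(u)=c}t_u\Big)^2\le R\sum_{c,r}\Big(\sum_{h(u)=c}t_{u,r}\Big)^2=R\sum_{u,r}t_{u,r}^2+RM\le\sum_ut_u^2+R\sum_ut_u+RM.$$
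Subtracting $\sum t_u^2$ gives $\sum_{u\ne v,\,h(u)=h(v)}t_ut_v\le4KR^2+RM$.

We have $\alpha_u\alpha'_v\le\hat\alpha\hat\alpha't_ut_v/(KR)^2$. So this list contributes at most
$$\frac{4\hat\alpha\hat\alpha'}{K}+\frac1{K^2}\cdot\frac{\hat\alpha\hat\alpha'}{R}M.$$
The sum over all lists is at most $(16+256)Z/K\le2^{-b}Z$. ∎

**Seeds.** Let $h$ have range $[0,H)$, and let $H$ and $q$ be powers of two. Following [Die96], a *seed* is a pair of integers $(g,g')\in[0,Hq)^2$, and it defines
$$\xi_u=\big\lfloor\big((g\,h(u)+g')\bmod Hq\big)/H\big\rfloor\in[0,q).\tag{2}$$
For a uniform seed, each $\xi_u$ is uniform, and $\xi_u,\xi_v$ are independent whenever $h(u)\ne h(v)$.

To see this, note that $gh(u)+g'$ is uniform modulo $Hq$ and independent of $g$. Given its value, $gh(v)+g'$ is uniform on a residue class modulo the largest power of two dividing $h(u)-h(v)$. That power divides $H$, so $\xi_v$ is uniform.

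## 4. Accelerated rounding

### The schedule

Here and in Section 6, a procedure runs in steps $j=0,1,\dots$. Step $j$ has an integer *speed* $b_j$, and we write $\beta_j=b_0+\dots+b_{j-1}$. Both procedures have two properties:

- a step of speed $b$ is $b$-cheap, with volume factor at most $2^{cb}$ for an absolute constant $c\ge1$;
- the procedure ends once $\beta_j$ exceeds a threshold that is $O(L)$.

Given $2c\le k\le L$, we use the speeds
$$b_j=k+\lfloor\beta_j/(2c)\rfloor.$$
Then $b_{j+1}\ge b_j+1$, $\beta_1=k$, and $\beta_{j+1}\ge(1+\frac1{2c})\beta_j$. So there are $O(\lambda(k))=O(\log L)$ steps, all speeds are $O(L)$, and
$$\sum_j\big(2^{-b_j}+1/L\big)\le2^{1-k}+o(1).\tag{3}$$
Also $2^{cb_j-\beta_j}\le2^{ck-\beta_j/2}$, and these numbers sum to $O(2^{ck})$. Therefore:

> (∗) If step $j$ works on $O(2^{-\beta_j}s)$ cells for every $j$, then the procedure is $k$-fast for input size $s$.

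### The rounding theorem

Consider an objective on Boolean variables $y_u$ of the form
$$F(y)=\Lambda(y)-Q(y),\qquad Q(y)=\sum_iA_i(y)A'_i(y).$$
Here $\Lambda$, $A_i=\sum_ua_{iu}y_u$ and $A'_i=\sum_ua'_{iu}y_u$ are linear forms with nonnegative coefficients. Each variable has a probability $p_u\in[N^{-O(1)},1]$ that is a power of two.

The input occupies $s$ cells and consists of the following *records*:

- one record for each variable;
- one record for each summand of $\Lambda$, where variables may repeat;
- for each $i$, a list with one record for each variable occurring in $A_i$ or $A'_i$.

Every record holds its variable's name and probability, and the relevant coefficients.

**Theorem 7.** Fix $\varepsilon\in(0,1]$. Let $X$ have independent Bernoulli coordinates with means $p_u$. Suppose that $\mathbb EF(X)\ge0$, and that we are given $U>0$ such that $\Lambda(p)\le U$ and $F(y)\le U$ for every Boolean $y$. Then for any $k_0(\varepsilon)\le k\le L$, a $k$-fast computation finds a Boolean $y$ with
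$$F(y)\ge\mathbb EF(X)-\varepsilon U.$$

*Proof.* For a fractional point $x$, let $\bar Q(x)$ be the expectation of $Q$ under independent coordinates with means $x$. Then
$$\bar Q(x)=\sum_i\Big(\sum_{u\ne v}a_{iu}a'_{iv}x_ux_v+\sum_ua_{iu}a'_{iu}x_u\Big)\tag{4}$$
and also
$$\bar Q(x)=\sum_i\Big(A_i(x)A'_i(x)+\sum_ua_{iu}a'_{iu}x_u(1-x_u)\Big).\tag{5}$$
Put $\bar F=\Lambda-\bar Q$. Being an average of values of $F$, it satisfies $\bar F(x)\le U$ everywhere.

Start with $x=p$. Call a variable and its records *live* if $0<x_u<1$, and let $\mathrm{live}(x)$ be the number of live records. We store only live records, each with its own copy of $x_u$. Each nonempty list also stores estimates of the sums of $a_{iu}$ and of $a'_{iu}$ over the variables already set to 1. These estimates are sums of scan totals, so their relative error is at most $\eta$.

**A random step of speed $b$.** Apply Lemma 6 with parameter $2b$ to the live records, using the weights $a_{iu}x_u$ and $a'_{iu}x_u$. By (5), $Z\le\bar Q(x)$.

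Use the resulting $h$ in (2), with $q=2^b$. For live $u$, put $x_u^+=\min(1,2^bx_u)$ and
$$x'_u=\begin{cases}x_u^+&\text{if }\xi_u<2^bx_u/x_u^+,\\0&\text{otherwise.}\end{cases}$$
Other coordinates do not change. The threshold is an integer, so $\mathbb Ex'_u=x_u$. A variable can remain live only if $x_u^+=2^bx_u$, and then it survives with probability $2^{-b}$. Hence
$$\mathbb E\Lambda(x')=\Lambda(x),\qquad\mathbb E\,\mathrm{live}(x')\le2^{-b}\,\mathrm{live}(x).\tag{6}$$

For $u\ne v$ we have $\mathbb E[x'_ux'_v]=x_ux_v$, unless both are live and $h(u)=h(v)$. In that case, $x'_u\le2^bx_u$ gives $\mathbb E[x'_ux'_v]\le2^bx_ux_v$. By (4) and Lemma 6,
$$\mathbb E\bar Q(x')\le\bar Q(x)+2^b2^{-2b}Z\le(1+2^{-b})\bar Q(x).\tag{7}$$

**The potential.** Put $\gamma=\gamma_0=\varepsilon/4$ and $\gamma_{j+1}=\gamma_j-2^{1-b_j}-1/L$. By (3), all $\gamma_j$ are nonnegative if $k_0$ is large enough. Define
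$$S_j(x)=\gamma U\,2^{\beta_j}\,\mathrm{live}(x)/s,$$
$$\Psi_j(x)=(1+\gamma_j)\big(\bar Q(x)+S_j(x)\big)-(1-\gamma_j)\Lambda(x).$$

**Choosing the seed.** In step $j$, make one copy of the stored records for each of the $2^{O(b_j)}$ seeds. For each seed, evaluate $\Lambda(x')$, $S_{j+1}(x')$ and $\bar Q(x')$, the last by (5). Summands and lists with no stored record contribute the same amount for every seed, so we omit them from the comparison.

Only sums and products of nonnegative numbers are involved, so each of the three evaluations has relative error $O(\eta)$. Bias the estimate of $\Lambda$ downward and the other two upward. Up to an additive term independent of the seed, we obtain a value $\tilde\Psi$ with
$$\Psi_{j+1}(x')\le\tilde\Psi\le\Psi_{j+1}(x')+\tfrac1L\big(\bar Q(x')+S_{j+1}(x')+\Lambda(x')\big).$$
By (6) and (7),
$$\mathbb E\tilde\Psi\le(1+\gamma_{j+1}+\tfrac1L)(1+2^{-b_j})\big(\bar Q(x)+S_j(x)\big)-(1-\gamma_{j+1}-\tfrac1L)\Lambda(x)\le\Psi_j(x).$$
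Choose a seed minimizing $\tilde\Psi$. For this seed, $\Psi_{j+1}(x')\le\Psi_j(x)$.

Now replace $x$ by $x'$, output the variables that became integral, update the stored sums, and compact the live records. The whole step is $b_j$-cheap. No live variable remains once $2^{\beta_j}\min_up_u\ge1$.

**Quality.** Since $\bar Q(p)\le\Lambda(p)\le U$ and $S_0(p)\le\gamma U$,
$$\Psi_0(p)\le-\bar F(p)+4\gamma U=-\mathbb EF(X)+\varepsilon U\le U.$$
At all times, $S_j(x)-\bar F(x)\le\Psi_j(x)\le\Psi_0(p)$. For the final Boolean point $y$, this gives $F(y)\ge\mathbb EF(X)-\varepsilon U$.

**Cost.** The same inequality and $\bar F\le U$ give $S_j(x)\le2U$. So at most $(2/\gamma)2^{-\beta_j}s$ records are live before step $j$, and (∗) applies. ∎

## 5. Maximal independent set and maximal matching

Consider a round on a graph with $\mu$ edges and no isolated vertices. From estimated degrees, compute powers of two $D_v$ with
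$$8\deg v\le D_v\le32\deg v.$$
For both problems we apply Theorem 7 with some $U\in[64\mu,128\mu]$ and $\varepsilon=2^{-10}$, so that $\varepsilon U\le\mu/8$. A variable with $y=1$ is called *marked*.

### Maximal independent set

Orient each edge toward the endpoint with the lexicographically larger pair $(D_v,v)$. Compute estimates $\omega_u\in[\mathrm{out}(u),2\,\mathrm{out}(u)]$ of the out-degrees. Put $p_u=1/D_u$ and $T_v(y)=\sum_{u\to v}D_uy_u$. We use the following variant of the estimators in [Lub86, Har17]:
$$F(y)=\sum_vT_v-\sum_v\frac{T_v^2}{4D_v}-\sum_u\omega_uD_uy_u\sum_{u\to w}y_w.$$
It has the required form, with $O(\mu)$ records.

*Upper bound.* Let $I$ be the set of marked vertices with no marked out-neighbor. It is independent. Let $\Gamma(I)$ be its set of neighbors.

If $v\notin\Gamma(I)$, every marked in-neighbor of $v$ lies outside $I$. So
$$\sum_{v\notin\Gamma(I)}T_v\le\sum_{u\text{ marked},\,u\notin I}\mathrm{out}(u)D_u,$$
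which is at most the third sum in $F$. For $v\in\Gamma(I)$, we use $T_v-T_v^2/(4D_v)\le D_v$. Therefore
$$F(y)\le\sum_{v\in\Gamma(I)}D_v\le64\cdot\#\{\text{edges meeting }\Gamma(I)\}\le U.$$

*Expectation.* The first sum has mean $\mu$. Since $D_u\le D_v$ whenever $u\to v$,
$$\mathbb ET_v^2\le\mathrm{in}(v)^2+\mathrm{in}(v)D_v\le\tfrac98\,\mathrm{in}(v)D_v.$$
So the second sum has mean at most $9\mu/32$. The third has mean at most $\sum_u\omega_u\deg(u)/D_u\le\mu/4$. Hence $\mathbb EF\ge15\mu/32$.

Theorem 7 gives $F(y)\ge\mu/4$. Add $I$ to the solution and delete $I\cup\Gamma(I)$. Then move all isolated vertices into the solution. This $k$-fast round removes at least $\mu/256$ edges. Repeating until the graph is empty yields an MIS, and Lemma 4 gives the bounds of Theorem 1.

### Maximal matching

The variables are the edges, numbered once at the start. For $e=uv$, put $D_e=\max(D_u,D_v)$ and $p_e=1/D_e$. Let
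$$F(y)=3\sum_eD_ey_e-\sum_v\Big(\sum_{e\ni v}D_ey_e\Big)\Big(\sum_{e\ni v}y_e\Big).$$
Write $f\sim e$ if $f\ne e$ and the two edges share an endpoint. On Boolean points,
$$F(y)=\sum_eD_ey_e\Big(1-\sum_{f\sim e}y_f\Big).$$
Since $\sum_{f\ni v}p_f\le1/8$ for every $v$, we have $\mathbb EF\ge3\mu/4$. Also $\Lambda(p)=3\mu$.

The marked edges with no adjacent marked edge form a matching $M$, and
$$F(y)\le\sum_{e\in M}D_e\le64\cdot\#\{\text{edges meeting a vertex of }M\}\le U.$$
Theorem 7 gives $F(y)\ge\mu/2$. Add $M$ to the solution, and delete its vertices and all isolated vertices. This removes at least $\mu/128$ edges, and Lemma 4 applies again.

## 6. Coloring

In this section $\deg v$ is the degree in the input graph, and $D_v$ is the least power of two exceeding it. Let $Y$ be the set of uncolored vertices, and put $W=\sum_{v\in Y}D_v$. Initially $W=O(N)$, and the original adjacency lists of $Y$ always have total size $O(W)$.

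We give a $k$-fast round that decreases $W$ by at least $W/16$. By Lemma 4, this completes the proof of Theorem 1. The potential below adapts those of [BKM20, GK21, GJ26] to palettes of different sizes.

### Capacities

A color is *available* to $v$ if it is at most $\deg v$ and no colored neighbor has it. For an interval of integers $J\subseteq[0,D_v)$, define its capacity $\sigma_v(J)$ according to the model.

- On the CRCW PRAM, $\sigma_v(J)$ is the number of available colors in $J$. At the start of the round we build a 0/1 array of available colors, using common writes.
- On the EREW PRAM, $\sigma_v(J)=\max\big(0,\ |J\cap[0,\deg v]|-\#\{\text{neighbors with a color in }J\}\big)$.

Both definitions have the following properties.

1. $\sigma_v(J)$ is an integer in $[0,|J|]$, and a single color has positive capacity only if it is available.
2. If $J$ is partitioned into intervals $J'$, then $\sigma_v(J)\le\sum\sigma_v(J')$.
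3. $\sigma_v([0,D_v))$ exceeds the number of uncolored neighbors of $v$.

Each vertex will hold a shrinking interval $J_v$ of positive capacity. The capacities of up to $2^b$ equal parts of $J_v$ can be overestimated within a factor $1+\eta$ by $O(1)$ passes, using $O(2^b|J_v|)$ cells for $v$. On the CRCW PRAM we scan the relevant part of the 0/1 array. On the EREW PRAM we maintain the list of neighbors with a color in $J_v$ and count exactly. That list has fewer than $|J_v|$ entries because $\sigma_v(J_v)>0$.

### State and potential

Orient the edges inside $Y$ toward the larger pair $(D_v,v)$. We use the schedule of Section 4. Before step $j$, each $v\in Y$ has either *quit* for this round or holds an aligned dyadic interval $J_v$ with
$$|J_v|=\max(1,2^{-\beta_j}D_v),\qquad\sigma_v(J_v)>0.$$
Initially $J_v=[0,D_v)$. Call $v$ *open* if it has not quit and $|J_v|>1$.

An arc $u\to v$ is a *conflict* if neither endpoint has quit and $J_u\subseteq J_v$. Its weight is $D_v/\sigma_v(J_v)$. Since $|J_u|\le|J_v|$, the two intervals are disjoint unless $J_u\subseteq J_v$. So a non-conflict never becomes a conflict. A conflict whose head is not open has no open endpoint, and never changes again. Define
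$$\Phi=2\sum_{v\text{ quit}}D_v+\sum_{\text{conflicts }u\to v}\frac{D_v}{\sigma_v(J_v)}.$$
By property 3, initially $\Phi\le W$.

### A step of speed $b$

Apply Lemma 5 with parameter $2b+1$ to the conflicts with an open head, with their weights rounded up to integers. The weights are at least 1, so rounding at most doubles them. The colliding conflicts therefore weigh at most $2^{-2b}\Phi$. Use the resulting $h$ in (2), with $q=2^{2b+1}$.

Each open $v$ splits $J_v$ into $\min(2^b,|J_v|)$ equal parts $J'$ and estimates their capacities. A scan lays out disjoint ranges with these estimated lengths inside some $[0,T)$. By property 2, $T\ge\sigma_v(J_v)$.

Cut $[0,T)$ into $q$ equal slots. If slot $\xi_v$ lies entirely inside the range of a part $J'$, then $v$ moves to $J'$. Otherwise $v$ quits. The ranges cover at least a $1-\eta$ fraction of $[0,T)$, and each range partially covers at most two slots. Hence
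$$\Pr[v\text{ moves to }J']\le(1+\eta)\frac{\sigma_v(J')}{\sigma_v(J_v)},\qquad\Pr[v\text{ quits}]\le\eta+2^{-b}.\tag{8}$$

Consider a conflict $u\to v$ of weight $w$ with $v$ open.

- If $h(u)\ne h(v)$, condition on the outcome for $u$. At most one part of $J_v$ keeps the conflict. By (8), its expected new weight is at most $(1+\eta)w$.
- In every case, summing (8) over all parts bounds its expected new weight by $2^b(1+\eta)w$.

Therefore
$$\mathbb E\Phi'\le(1+\eta)(1+2^{-b})\Phi+2(\eta+2^{-b})W.$$

For every seed, estimate the part of $\Phi'$ contributed by the currently open vertices and the conflicts into them. This is a sum of nonnegative terms, so we obtain it with relative error $O(\eta)$. The rest of $\Phi'$ does not depend on the seed. The seed with the smallest estimate gives
$$\Phi'\le\Phi+O(\eta+2^{-b})(\Phi+W).$$
By (3), $\Phi\le3W/2$ holds throughout if $k_0$ is large enough.

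**Cost.** The step is $b$-cheap. It involves only the open vertices, their capacity data, and the conflicts into them, which we store at both endpoints with cross pointers. Before step $j$, the open intervals have total length at most $2^{-\beta_j}W$. Each conflict into an open $v$ has weight at least $D_v/|J_v|=2^{\beta_j}$, so there are at most $\frac32\cdot2^{-\beta_j}W$ such conflicts. Thus (∗) applies.

### Finishing the round

At the end, every vertex that has not quit holds one available color, of capacity 1. Recompute the conflicts from the adjacency lists. They are exactly the arcs whose endpoints hold the same color. Put $p_v=1/2$ and
$$F(y)=\sum_{v\text{ not quit}}D_vy_v-\sum_{\text{conflicts }u\to v}D_vy_uy_v.$$
Then $\mathbb EF=W/2-\Phi/4\ge W/8$. Theorem 7, with $U\in[W,2W]$ and $\varepsilon=1/32$, gives $F(y)\ge W/16$.

Permanently color every marked $v$ that has no conflict $u\to v$ with $u$ marked. The partial coloring stays proper. The values $D_v$ of the newly colored vertices sum to at least $F(y)\ge W/16$. This proves Theorem 1. ∎

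## 7. Set cover

We now prove Theorem 2. We work on the EREW PRAM, so all counts are exact. We may assume that $\varepsilon\le1/8$ is a power of two. The outline is the bucketed greedy algorithm of [BRS94, BPT11].

We use one standard fact: $\ell$ items with keys in a range of size $O(L)$ can be stably sorted with $O(\ell+L)$ work and $O(L)$ depth. To do so, count keys sequentially in blocks of $L$ items and take prefix sums of the counts in key order.

### Phases

Put $z_0=1$ and $z_{j+1}=\lceil(1+\varepsilon)z_j\rceil$. Process the $O(\log d)$ thresholds $z_j\le d$ in decreasing order. During the phase with threshold $z$, every set has fewer than $(1+\varepsilon)z$ uncovered elements. The phase ends when every set has fewer than $z$. After the last phase, all elements are covered.

The *working graph* of phase $j$ consists of the sets of original size at least $z_j$ and their uncovered elements. Each such set contributes at most $2z_j$ incidences. The thresholds grow geometrically, so the working graphs have total size $O(N)$.

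They can also be built with $O(N)$ total work. At the start, stably sort both sides of the incidence array by the original size class of the set. This gives the incidence graph of each class. Before a phase, merge its class into the previous working graph and delete the covered elements. Each element has at most two lists to concatenate, and they find each other through an array indexed by elements.

### A round within a phase

Consider the subgraph formed by the sets that still have at least $z$ uncovered elements, restricted to those elements. We extract it once per phase and then update it after each round. Let it have $\mu$ incidences, and let $f(e)$ be the number of its sets containing $e$.

Put $B=8/\varepsilon^2$, and let $D_e$ be the power of two in $[Bf(e),2Bf(e))$. Let $D_S$ be the $\lceil(1-\varepsilon)|S|\rceil$-th smallest value $D_e$ over $e\in S$. We find it by sorting the keys $\log D_e$ if $|S|\ge L$, and by sequential linear-time selection otherwise. This costs $O(\mu)$ work and $O(L)$ depth, the same as one EREW pass.

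Call $e\in S$ *low* for $S$ if $D_e\le D_S$, and *high* for $S$ if $D_e\ge D_S$. An element may be both. At least $(1-\varepsilon)|S|$ elements of $S$ are low, and at least $\varepsilon|S|$ are high.

Put $p_S=1/D_S$ and $T_e=\sum_{S:\,e\text{ high for }S}D_Sy_S$. Let
$$F(y)=\sum_e\Big(T_e-\frac{T_e^2}{4D_e}\Big)-\frac2\varepsilon\sum_e\ \sum_{\substack{S\ne S'\\ e\text{ low for both}}}D_Sy_Sy_{S'},$$
where the inner sum is over ordered pairs. Call the second part the *penalty*. As for matching, adding its diagonal terms to both $\Lambda$ and $Q$ puts $F$ in the form of Theorem 7. There are $O(\mu)$ records, and $\Lambda(p)\le(1+2/\varepsilon)\mu$.

*Expectation.* If $e$ is high for $g$ sets, then $\mathbb ET_e=g$ and $\mathbb ET_e^2\le g^2+gD_e\le2gD_e$. So the first sum has mean at least $\varepsilon\mu/2$. The penalty has mean at most $\frac2\varepsilon\sum_ef(e)^2/D_e\le\varepsilon\mu/4$. Hence $\mathbb EF\ge\varepsilon\mu/4$.

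*Selection.* Add a marked set $S$ to the cover if fewer than $\varepsilon z$ of its low elements are low for another marked set. A marked set that is not added contributes at most $2zD_S$ to $\sum_eT_e$ and at least $2zD_S$ to the penalty. As for MIS, it follows that
$$F(y)\le\sum_{e\text{ newly covered}}D_e\le2B\sum_{e\text{ newly covered}}f(e)\le2B\mu.$$

Theorem 7, with $U=2B\mu$ and error parameter $\varepsilon/(16B)$, gives $F(y)\ge\varepsilon\mu/8$. So the round removes a constant fraction of the incidences. By Lemma 4, a phase has depth $O(L^2)$, and its work is linear in the size of its working graph, plus $N^{o(1)}$. Summing over the phases gives the work and depth claimed in Theorem 2.

### Approximation ratio

Each added set has at least $(1-2\varepsilon)z$ newly covered elements that are low for it and for no other marked set. Spread its unit cost evenly over these elements. Every element is charged at most once, in the round in which it is covered.

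Take a set $S^*$ of an optimal cover, and list its elements in reverse order of covering. At the start of the round that covers the $i$-th element, $S^*$ has at least $i$ uncovered elements. Hence $i<(1+\varepsilon)z$, and that element is charged at most $\frac{1+\varepsilon}{(1-2\varepsilon)i}$.

The cover therefore has size at most $\frac{1+\varepsilon}{1-2\varepsilon}H_d\cdot\mathrm{OPT}$. Rescaling $\varepsilon$ proves Theorem 2. ∎
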